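\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\EXP}{\textsc{Exptime}}
\newcommand{\PSP}{\textsc{Pspace}}
\newcommand{\RB}{\textsc{2-Bandit}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\out}{\operatorname{out}}
\newcommand{\Next}{\operatorname{Next}}
\newcommand{\Acc}{\operatorname{Acc}}
\newcommand{\code}[1]{\langle #1\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\gadget}[1]{\smallskip\noindent\textbf{#1 gadget:}}
\newcommand{\scenario}[1]{\smallskip\noindent\textbf{Scenario of #1:}}

\title{The two-state restless bandit problem is \EXP-complete}
\author{Claude}
\date{Autonomous unpublished manuscript}

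\begin{document}
\maketitle

\begin{abstract}
In the restless bandit problem a controller watches several Markov chains,
called arms, and activates one of them in each step. Every arm, active or not,
incurs a cost and moves, by rules that depend only on its own state and on
whether it is active. The task is to minimise the average or the discounted cost.
Papadimitriou and Tsitsiklis [Math.\ Oper.\ Res.\ 24(2), 293--305 (1999)]
proved the problem \PSP-hard, using arms whose number of states grows with the
instance. This left open the complexity for arms of bounded size.
We prove that the problem is \EXP-complete already when every arm has two states.
This holds for both cost criteria, with all transition probabilities positive
and all arms Whittle indexable.

\medskip\noindent\textbf{Keywords:} restless bandits, Markov decision processes,
Whittle index, computational complexity, \EXP-completeness, games against nature
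\end{abstract}

\section{Introduction and motivation}

The \emph{restless bandit problem}, introduced by Whittle~\cite{Whi}, concerns a
controller and finitely many \emph{arms}. Each arm has a finite set of states and
an initial state. In every step the controller sees all the states and makes exactly
one arm \emph{active}; the others are \emph{passive}.
(Whittle allows any fixed number of active arms. One will suffice for us.)
Each arm then incurs a cost and moves to a random state, independently of the other
arms. Its cost and its transition probabilities depend only on its current state and
on whether it is active. A \emph{policy} chooses the active arm, possibly using the
history and randomness. Let $c_t$ be the expected cost of step $t$ under a policy,
summed over the arms, and let $C_t=c_0+\dots+c_{t-1}$.
The \emph{average cost} of the policy is $\limsup C_t/t$.
Its \emph{discounted cost}, for a factor $0<\gamma<1$, is
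$(1-\gamma)\sum_{t\ge0}\gamma^tc_t$.

This is a standard model for sharing a scarce resource among independent
processes; see Ni\~no-Mora~\cite{Nino} for a survey.
If passive arms neither move nor incur costs, the discounted problem is solved by
the index rule of Gittins and Jones~\cite{GJ}.
Whittle extended the index to a class of restless arms, called \emph{indexable}.
Indexability can be tested, and the index computed, in polynomial time~\cite{GGK}.
The resulting policy need not be optimal, though Weber and Weiss~\cite{WW} gave a
condition under which it is asymptotically optimal for many identical arms.
Guha, Munagala and Shi~\cite{GMS} found constant-factor approximation algorithms for
several subclasses. The arms met in applications are often very small. For example,
the public health programme described in~\cite{Mate} models each participant by an
arm with two states.

We study the exact optimisation problem for such arms.

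\begin{definition}
An instance of \RB\ consists of arms with two states each, a threshold~$r$ and, in
the discounted version, a factor $\gamma$. All numbers are rational and written in
binary. The problem is to decide whether some policy has average (respectively,
discounted) cost at most~$r$.
\end{definition}

The closest earlier result is due to Papadimitriou and Tsitsiklis~\cite{PT}.
They proved that the optimal control of queueing networks is \EXP-complete, and that
the restless bandit problem is \PSP-hard, even with deterministic transitions.
Their arms have state spaces that grow with the instance.
Markov decision processes described by binary variables are known to be
\EXP-complete (Littman~\cite{Lit}), but there the transition of one variable may
depend on the other variables. An arm cannot read another arm, and a two-state arm
has no room even for a counter. We are not aware of an earlier hardness result,
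even \textsc{NP}-hardness, that addresses the following question.

\begin{question}\label{q:main}
What is the complexity of the restless bandit problem when the number of states of
each arm is bounded by a constant? Is the case of two states solvable in polynomial time?
\end{question}

With one state per arm the problem is trivial. Our result settles all other cases.

\begin{theorem}\label{t:main}
\RB\ is \EXP-complete under polynomial-time reductions, for the average cost and for
the discounted cost. This remains true if all transition probabilities are positive.
\end{theorem}

Positive probabilities make the system ergodic under every stationary policy, so
this common assumption does not help. Neither does indexability.
The next two corollaries are proved in Section~\ref{s:main}.

\begin{corollary}\label{c:index}
The restless bandit problem is \EXP-complete for indexable two-state arms.
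\end{corollary}

\begin{corollary}\label{c:time}
There is a constant $c>0$ such that every deterministic algorithm for \RB\ takes more
than $2^{n^c}$ steps on infinitely many inputs, where $n$ is the input length.
Moreover, \RB\ is not in \PSP\ unless $\PSP=\EXP$.
\end{corollary}

In reducing from a formula game we follow the proof by \v S\'amal and Valla~\cite{SV} that the guarding game
is complete for exponential time. They store the variables of a formula game of
Stockmeyer and Chandra~\cite{SC} in small cells, and they enforce the rules by
threats that are never carried out in correct play. Our gadgets are loosely analogous: the cells are arms, and the
threat is a very unlikely failure of one further arm. The main new step is to make
this single threat evaluate an arbitrary circuit on the states of the other arms.

The hard instances are close to easy ones in two respects. If there is only a bounded
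number of different two-state arms, it is enough to count the arms of each kind in
each state, and the problem becomes polynomial. Also, our reduction uses exponentially
small probabilities, and its gap is exponentially small relative to the largest cost.
The theorem therefore concerns exact and high-precision optimisation.
It does not exclude good approximation algorithms.

\section{The \EXP-completeness proof}

\subsection{An algorithm in \EXP}

\begin{lemma}\label{l:upper}
Both versions of \RB\ are in \EXP.
\end{lemma}

\begin{proof}
For an input of length $n$, the arms together form a Markov decision process with at
most $2^n$ states and $n$ actions, which can be written down in time $2^{O(n)}$.
The optimal average and discounted costs of an explicitly given process can be
computed in polynomial time by linear programming~\cite{PT87,Put}.
\end{proof}

\subsection{Reduction from a formula game against nature}

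A \emph{formula game} consists of an integer $D\ge1$ in binary, a bit string $z_0$,
and Boolean circuits $\Next$ and $\Acc$. It starts with $z=z_0$ and has $D$ rounds.
In each round nature tosses a fair coin $\xi\in\{0,1\}$, the player then chooses
$y\in\{0,1\}$, and $z$ is replaced by $\Next(z,\xi,y)$. The player wins if $\Acc(z)=1$
at the end. The \emph{value} of the game is the largest winning probability he can achieve.

Replacing the opponent by a coin in the games of~\cite{SC} could leave a doubly
exponentially small gap, which is too little for us. We use instead a scaled-up form of
the theorem of Goldwasser, Kalai and Rothblum~\cite{GKR} that every language in
\textsc{P} has a public-coin proof with a log-space, polynomial-time verifier.
The lemma and its method are theirs. We include a proof of the form we need.

\begin{lemma}\label{l:formula}
For every $L\in\EXP$ there is a polynomial-time map taking a word $w$ to a formula
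game whose value is $1$ if $w\in L$, and at most $1/2$ otherwise.
\end{lemma}

\begin{proof}
Write the successive configurations of a one-tape machine for $L$ on $w$ as bit strings
$b_0,\dots,b_{2^m}$ indexed by $\{0,1\}^m$, with $m$ polynomial in $|w|$.
In the usual encoding, each bit of $b_0$ is computable in polynomial time from its index.
Each bit of $b_{t+1}$ is a function of $d=O(1)$ bits of $b_t$, and this function and
the $d$ indices are computable in polynomial time. Finally, $w\in L$ if and only if
$b_{2^m}(0)=1$.

Let $\mathbb F$ be the smallest field of characteristic two with at least $2dm4^m$
elements. Put
\[
P_t(x)=\sum_{i\in\{0,1\}^m}b_t(i)\chi_i(x),\qquad
\chi_i(x)=\prod_{j:\,i_j=1}x_j\prod_{j:\,i_j=0}(1-x_j)\qquad(x\in\mathbb F^m).
\]
A \emph{claim at level $t$} is an assertion $P_t(x)=c$. A verifier, talking to a prover,
\emph{merges} two claims $P_t(x_0)=c_0$ and $P_t(x_1)=c_1$ as follows.
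The prover sends a polynomial $q$ of degree at most $m$, supposedly
$\lambda\mapsto P_t(x_0+\lambda(x_1-x_0))$. The verifier rejects unless $q(0)=c_0$ and
$q(1)=c_1$. It then draws $\lambda\in\mathbb F$ uniformly and keeps only the claim
$P_t(x_0+\lambda(x_1-x_0))=q(\lambda)$. Call the merge \emph{unlucky} if $q$ is not the
correct polynomial but the new claim is true. This has probability at most $m/|\mathbb F|$.

The verifier starts with the claim $P_{2^m}(0)=1$. Given a claim $P_{t+1}(x)=c$, it runs
through all indices $i$, asks for the $d$ bits of $b_t$ that determine $b_{t+1}(i)$, and
accumulates the sum defining $P_{t+1}(x)$. It rejects if the sum is not $c$.
Each bit received is a claim at level $t$, and these claims are merged into one as they
arrive. The verifier continues with the merged claim. At level $0$ it checks the claim
by direct summation.

If $w\in L$, a truthful prover is always accepted. If $w\notin L$, the first claim is
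false. A false claim at level $t+1$ passes the test of the sum only if some bit
received is false, and then the merged claim is false unless some merge is unlucky.
There are at most $d4^m$ merges, so the verifier accepts with probability at most $1/2$.

The verifier uses polynomial space and exponential time, including an exhaustive search
for an irreducible polynomial defining $\mathbb F$. Let $z$ be its configuration, $\Next$
its step function and $D$ a bound on its running time. It reads its random bits from
$\xi$ and the prover's messages from $y$, and it keeps its configuration after halting.
\end{proof}

The rest of the reduction has two stages. First we turn the formula game into a game on
sets, in which elements appear at random and the player can only erase them.
Then we represent each element by an arm and make the controller pay the cost of that game.

\subsection{The erasing game}

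An \emph{erasing game} consists of a finite set $U$ with a distinguished element $p$
(the \emph{prize}), a power of two $K$, and a circuit computing a function
$f\colon 2^U\to\{-K,\dots,K-1\}$. Its \emph{events} are $+e$ for $e\in U$, and $-p$.
We write $S*a$ for the result of applying the event $a$ to $S\subseteq U$: the event $+e$
inserts $e$, and $-p$ deletes $p$. In every round a uniformly random event is applied to
the current set. The player then erases any elements he likes and pays $f$ of the
remaining set. The next lemma gives certificates that his optimal average cost is
negative, or non-negative. Only the certificates are used later.

\begin{lemma}\label{l:erase}
From a formula game one can compute in polynomial time an erasing game with the
following properties.
\begin{enumerate}
\item If the formula game has value at most $1/2$, there is a function
$V\colon2^U\to[-K,K]$, non-increasing with respect to inclusion, such that
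\begin{equation}\label{e:no}
f(S)+\sum_a\bigl(V(S*a)-V(S)\bigr)\ge0\qquad\text{for all }S\subseteq U.
\end{equation}
\item If it has value $1$, there are a family $\mathcal S\subseteq2^U$ containing
$\emptyset$, a function $W\colon\mathcal S\to[-K,K]$, and \emph{responses}
$S^a\in\mathcal S$ for all $S\in\mathcal S$ and all events $a$, such that
$S^a\subseteq S*a$, $S^a=S$ whenever $S*a=S$, and
\begin{equation}\label{e:yes}
f(S)+\sum_a\bigl(W(S^a)-W(S)\bigr)\le-1/K\qquad\text{for all }S\in\mathcal S.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
The \emph{nodes} are the root $v_0=(0,z_0)$ and all pairs $v=(t,z)$ with $1\le t\le D$.
For $t<D$, the \emph{successors} of $(v,\xi)$ are the nodes $(t+1,\Next(z,\xi,y))$,
$y\in\{0,1\}$. Put $\val(v)=\Acc(z)$ if $t=D$. For $t<D$, let $\val(v,\xi)$ be the largest
value of a successor of $(v,\xi)$, and let $\val(v)=(\val(v,0)+\val(v,1))/2$.
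The value of the formula game is $\val(v_0)$.

\smallskip\noindent\emph{The elements.}
Write the nodes as strings of $s$ bits. The set $U$ consists of $p$ and two disjoint
\emph{banks}. A bank has two \emph{keys} $k_0,k_1$, two \emph{coins} $o_0,o_1$, and two
\emph{code elements} for each of the $s$ positions and each bit value.
The node $v=(t,z)$ uses bank number $t\bmod 2$. Its \emph{code} $\code v$ consists of the
$2s$ code elements of that bank that agree with $v$. Thus
\begin{equation}\label{e:dist}
|\code u\setminus\code v|\ge2\qquad\text{for all nodes }u\ne v.
\end{equation}
With the keys and coins of the bank of $v$, put
\[
A(v)=\code v\cup\{k_0,k_1\},\qquad B(v,\xi)=\code v\cup\{k_\xi,o_\xi\},\qquad
F(v)=\code v\cup\{p\}.
\]
A \emph{part} of $A(v)$ is a subset of $A(v)$ that does not contain all of $\code v$.
The following table lists the \emph{legal} sets, with their cost $f$ and a potential $V_0$.
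In it $v=(t,z)$, and in a building set $P$ is a part of $A(v')$ for some successor $v'$
of $(v,\xi)$.
\[
\begin{array}{llll}
\text{type}&\text{set}&f&V_0\\ \hline
\text{starting}&\text{a part }P\text{ of }A(v_0)&0&-4\val(v_0)\\
\text{waiting}&A(v),\ t<D&8&-4t-4\val(v)\\
\text{building}&B(v,\xi)\cup P,\ t<D&0&-4(t+1)-4\val(v,\xi)\\
\text{final}&A(v),\ t=D&0&-4D-4\val(v)\\
\text{collecting}&F(v),\ t=D&3-4D-4\Acc(z)&-4D-4\val(v)
\end{array}
\]
Let $K$ be the least power of two exceeding $(|U|+1)(4D+4)$, and put $f=K-1$ on all
other sets. A starting set contains no code. Every other legal set contains exactly one
code $\code v$, and we call $v$ its \emph{base}. Hence $f$ is well defined and computable
in polynomial time.

The keys keep the coin tosses honest. To exchange an unwelcome coin, the player has to
return to a waiting set, and the wait costs at least as much as he can gain.
The following claim makes this precise.

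\smallskip\noindent\emph{Claim.}
If $S$ is legal, $e\in U$ and $S'\subseteq S\cup\{e\}$ is legal, then $V_0(S')\ge V_0(S)$,
unless $S=A(v)$ is waiting, $e=o_\xi$ is a coin of its bank, and $S'=B(v,\xi)$.

\smallskip
Suppose first that $S'$ is starting. If $S$ is starting or equals $A(v_0)$, the potentials
are equal. Otherwise $V_0(S)\le-4\le V_0(S')$.

Now let $S'$ have a base $u$ which is not the base of $S$. By~\eqref{e:dist}, $S$ is
starting or building, its part $P$ is a part of $A(u)$, and $e\in\code u$; moreover $u=v_0$
in the first case, and $u$ is a successor of $(v,\xi)$ in the second.
Then $S\cup\{e\}$ contains neither $p$ nor a coin from the bank of $u$.
So $S'=A(u)$, and $V_0(S')\ge V_0(S)$ by the definition of $\val$.

Finally, let $S$ and $S'$ have the same base $v=(t,z)$. If $t=D$, their potentials are equal.
If $S$ is waiting, then $S'=S$ or we are in the exceptional case.
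If $S$ is building with the coin $o_\xi$, then $S\cup\{e\}$ misses $k_{1-\xi}$ or
$o_{1-\xi}$. So $S'$ is either building with the same coin and the same potential,
or $S'=A(v)$ and $V_0(S')\ge-4(t+1)\ge V_0(S)$. This proves the claim.

\smallskip\noindent\emph{Proof of 1.}
Let $V(S)$ be the minimum of $V_0$ over the legal subsets of $S$; note that $\emptyset$ is
legal. The function $V$ is non-increasing and has values in $[-4D-4,0]$.
So \eqref{e:no} holds for illegal sets by the choice of $K$.

By the claim, $V=V_0$ on legal sets, and an insertion changes $V$ at a legal set only in the
exceptional case. At a waiting set $A(v)$ the two coins contribute
\[
\sum_{\xi}\bigl(V_0(B(v,\xi))-V_0(A(v))\bigr)=-8,
\]
which cancels $f$. Among the legal sets, the event $-p$ changes only the collecting ones.
It turns $F(v)$ into $\code v$, whose legal subsets are all starting, so it raises $V$ by
$4D+4\val(v)-4\val(v_0)$. The left side of \eqref{e:no} is therefore $3-4\val(v_0)\ge1$ at
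collecting sets, and $0$ at all other legal sets.

\smallskip\noindent\emph{Proof of 2.}
For every non-final node $v$ of value $1$ and every $\xi$, fix a successor $v'$ of $(v,\xi)$
of value $1$. Order each set $A(u)$ with the keys first, so that its proper prefixes are parts.
The player responds as follows.
\begin{itemize}
\item In a starting or building set he accepts the next element of $A(v_0)$ or $A(v')$,
respectively. When that set becomes complete, he erases everything else.
\item In a waiting set $A(v)$ he answers $+o_\xi$ by $B(v,\xi)$.
In a final set $A(v)$ he answers $+p$ by $F(v)$.
\item In a collecting set he answers $-p$ by $\emptyset$.
\end{itemize}
In all other cases $S^a=S$. Let $\mathcal S$ consist of the sets reachable from $\emptyset$
by these responses. All nodes involved have value $1$. Hence
$f(S)+\sum_a(V_0(S^a)-V_0(S))$ is $-1$ at collecting sets and $0$ elsewhere in $\mathcal S$.

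Call the responses in the first two items \emph{advances}. The number $\omega(S)$ of advances
needed to reach $S$ from $\emptyset$ depends only on $t$, the type of $S$ and $|P|$, and
each advance increases it by one. It is at most $\Omega=(D+1)(2s+3)\le K/2$.
Put $W=V_0-\omega/(2\Omega)$. Every non-collecting set in $\mathcal S$ has an advance, so there
the left side of \eqref{e:yes} is at most $-1/(2\Omega)\le-1/K$.
At a collecting set it is at most $-1+1/2$.
\end{proof}

From now on an erasing game $(U,p,K,f)$ is fixed.

\subsection{The Cells}

The two states of every arm are called \emph{ready} and \emph{spent}.
Activating a spent arm costs $1$; we call this the \emph{idle cost}.
The only other costs are the tiny holding costs of Section~\ref{s:gate}.
We use three probabilities $\eps\le\alpha\le\beta$, which are fixed in Section~\ref{s:big}.

There is a \emph{slow} Cell for each element of $U$, and there are further \emph{fast} Cells.
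Let $I\supseteq U$ be the set of all Cells and $N=|I|$. We write $X\subseteq I$ for the set of
ready Cells before a step, and $X'$ for this set after the step.

\gadget{Cell}
The Cell $i$ has an integer parameter $m_i\ge2$. Its transition consists of three stages,
with independent random choices.
\begin{enumerate}
\item If it is ready and active, it becomes spent with probability $q_i=1/(m_i-1)$.
\item It receives a \emph{tick}, which makes it ready, with probability $\alpha$ if it is slow
and $\beta$ if it is fast.
\item It \emph{decays}, which makes it spent, with probability $\alpha$ if $i=p$ and $\eps$
otherwise.
\end{enumerate}

\scenario{the Cells}
A tick of a slow Cell $e$ is the event $+e$, and a decay of $p$ is the event $-p$.
The controller erases an element by activating its Cell until it is spent.
The fast Cells will hold the values of the gates of the circuit for $f$.

\subsection{The Reserve}

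\gadget{Reserve}
This is one more arm, whose transitions do not depend on the action.
If ready, it \emph{fails} (becomes spent) with probability $\eps$.
If spent, it becomes ready with probability $1/2$.

\scenario{the Reserve}
Normally the controller can pass for free by activating the Reserve.
After a failure he has to use up the ready Cells to avoid the idle cost.
Ignoring ticks and decays, the expected idle cost until the Reserve returns is then
\[
\Psi(X)=\frac2{m(X)},\qquad\text{where } m(X)=\prod_{i\in X}m_i.
\]
So the threat of a failure acts as a running cost $\eps\Psi(X)$, which is not additive over the arms.

\smallskip
To state this exactly, let $h_\Psi$ be $\Psi(X)$ if the Reserve is spent and $0$ if it is ready.
For a given state and action, let $\Delta_\Psi$ be the idle cost of the step plus the expected
change of $h_\Psi$.

\begin{lemma}\label{l:reserve}
\begin{enumerate}
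\item If the Reserve is spent, then $\Delta_\Psi\ge-N\beta$. If moreover a ready Cell is
activated or $X=\emptyset$, then $\Delta_\Psi\le N\alpha$.
\item If the Reserve is ready, then $\Delta_\Psi\ge\eps\Psi(X)-2\eps N\beta$.
If moreover a ready arm is activated, then $\Delta_\Psi\le2\eps$, and if this arm is the
Reserve, then $\Delta_\Psi\le\eps\Psi(X)+2\eps N\alpha$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $X^\circ\subseteq X$ be the ready set after stage~1. The function $\Psi$ is decreasing,
with values in $(0,2]$. Some tick occurs with probability at most $N\beta$, and some decay with
probability at most $N\alpha$. Hence
\[
\Ex\Psi(X^\circ)-2N\beta\le\Ex\Psi(X')\le\Ex\Psi(X^\circ)+2N\alpha.
\]
Let the Reserve be spent, so that $\Delta_\Psi$ is the idle cost plus
$\frac12\Ex\Psi(X')-\Psi(X)$. If a ready Cell $i$ is activated, then
$\Ex\Psi(X^\circ)=(q_im_i+1-q_i)\Psi(X)=2\Psi(X)$ and the idle cost is $0$.
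Otherwise $X^\circ=X$ and the idle cost is $1$, and $1+\frac12\Psi(X)\ge\Psi(X)$ with equality
for $X=\emptyset$. This gives part~1.

If the Reserve is ready, then $\Delta_\Psi$ is the idle cost plus $\eps\Ex\Psi(X')$.
Part~2 follows since $\Psi(X^\circ)\ge\Psi(X)$, with equality if the Reserve is activated.
\end{proof}

\subsection{The Formula Gate}\label{s:gate}

We now choose the parameters $m_i$ and the holding costs so that the threat evaluates $f$.
Take a circuit of \textsc{nand} gates that computes the binary digits of $f(S)+K$ from the
indicator vector of $S$. We may assume that every input feeds some gate and that the output
digits are the values of distinct gates.

\gadget{Formula Gate}
For each gate $g$ introduce two fast Cells, $g$ and $\bar g$. Let $x_i\in\{0,1\}$ indicate
whether $i\in X$. To a gate $g$ with inputs $i,j$ we attach the equation
\begin{equation}\label{e:gate}
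x_i+x_j+2x_g+x_{\bar g}=3.
\end{equation}
For given $x_i,x_j$ it has exactly one solution, and in that solution $x_g=1-x_ix_j$.
So for each $S\subseteq U$ exactly one set $T(S)\subseteq I$ with $T(S)\cap U=S$ satisfies all
the equations.

We encode the equations by primes, as in the hardness proof for \textsc{Subset Product}
(see~\cite{GaJo}). Assign the first primes to the gates, $\pi_g$ to the gate $g$. Let
$m_i=\prod_g\pi_g^{\,a_{gi}}$, where $a_{gi}$ is the coefficient of $x_i$ in the equation of $g$,
and let $Q=\prod_g\pi_g^3$. Then $m_i\ge2$ for all $i$, and by unique factorisation
\begin{equation}\label{e:product}
m(X)=Q\quad\Longleftrightarrow\quad X=T(X\cap U).
\end{equation}

Let $\out(X)$ be the number whose binary digits are the $x_g$ of the output gates, minus $K$.
It is an affine function of the $x_i$, with $|\out(X)|\le K$ and $\out(T(S))=f(S)$. Put
\[
\sigma=\frac1{8KQ^3},\qquad\tau=\frac\sigma K,\qquad
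\varphi(X)=\frac2Q\Bigl(\sum_{i\in X}l_i-l-1\Bigr)+\sigma\out(X),
\]
where $l_i$ and $l$ are rational approximations of $\ln m_i$ and $\ln Q$ with error at most
$\tau/(10(N+1))$. In every step the arms incur the \emph{holding cost} $\eps\varphi(X)$.
This is possible because $\varphi$ is affine: each ready Cell pays $\eps$ times its own
coefficient, and the Reserve pays $\eps$ times the constant term.

\begin{lemma}\label{l:gate}
Let $X\subseteq I$ and $S=X\cap U$. Then $\Psi(X)+\varphi(X)\ge\sigma f(S)-\tau/10$.
If $X=T(S)$, then also $\Psi(X)+\varphi(X)\le\sigma f(S)+\tau/10$.
\end{lemma}

\begin{proof}
Let $\psi(y)=y-1-\ln y$. Up to an error of at most $\tau/10$,
\[
\Psi(X)+\varphi(X)=\frac2Q\,\psi\Bigl(\frac Q{m(X)}\Bigr)+\sigma\out(X).
\]
If $X=T(S)$, the right side is $\sigma f(S)$ by~\eqref{e:product}.
Otherwise $y=Q/m(X)$ is at least $Q/(Q-1)$ or at most $Q/(Q+1)$.
The function $\psi$ is convex with $\psi(1)=\psi'(1)=0$ and $\psi''(y)=y^{-2}$.
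By Taylor's formula at these two points, $\psi(y)\ge1/(2(Q+1)^2)\ge1/(8Q^2)$.
The right side is then at least $1/(4Q^3)-\sigma K=\sigma K\ge\sigma f(S)$.
\end{proof}

\subsection{The big picture: assembling the instance}\label{s:big}

The instance is built in the following order.
\begin{enumerate}
\item Construct the circuit, the Cells, the numbers $m_i$ and the function $\varphi$.
\item Let $R$ be the least integer that is at least $100$, $N$, $1/\tau$, every $m_i$, and the
sum of the absolute values of the coefficients of $\varphi$, including its constant term.
\item Put $\beta=R^{-10}$, $\alpha=R^{-20}$ and $\eps=R^{-30}$.
\item Add the Reserve. Initially the Reserve is ready and all Cells are spent.
\end{enumerate}
All numbers have polynomially many bits and can be computed in polynomial time.
Because of ticks and decays, all transition probabilities are positive. We shall use that
\[
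|\varphi|\le R,\qquad 1/q_i\le R,\qquad \tau\ge1/R,\qquad \sigma K\le1/8.
\]

The time scales are separated as follows. Erasing is quicker than the fast ticks, so the
controller can keep unwanted Cells spent. The fast ticks are quicker than the events, so the
gates almost always have their correct values. Failures are so rare that the damage they do to
the stored set is negligible, although their threat determines the cost.

\subsection{Proof of correctness}

Both bounds use the standard potential method for Markov decision processes~\cite{Put}.
Let $h$ be a function of the current situation with $|h|\le3$. Let $\Delta_t$ be the cost of
step $t$ plus the expected change of $h$ in this step, given the history and the action. Then
\begin{equation}\label{e:tele}
\Bigl|\,C_t-\sum_{j<t}\Ex\Delta_j\Bigr|\le6.
\end{equation}
By induction on $t$, the Reserve is spent at time $t$ with probability at most $2\eps$,
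whatever the policy.

In each step the $|U|+1\le N$ events occur independently, each with probability $\alpha$.
A \emph{mishap} is a failure of the Reserve or a decay of a Cell other than $p$.
In each step a mishap has probability at most $N\eps$.

\begin{lemma}\label{l:one}
Consider one step. Let $Y$ be a random variable and let $y_a$ be numbers indexed by the events,
all of absolute value at most $2K$. Suppose that, in the absence of a mishap, $Y=0$ if no event
occurs and $Y=y_a$ if $a$ is the only event that occurs. Then
\[
\Bigl|\frac{\eps\sigma}\alpha\,\Ex Y-\eps\sigma\sum_ay_a\Bigr|\le\eps R^{-9}.
\]
\end{lemma}

\begin{proof}
The probability that $a$ is the only event lies between $\alpha-N\alpha^2$ and $\alpha$.
Two or more events occur with probability at most $N^2\alpha^2/2$. Hence
\[
\Bigl|\Ex Y-\alpha\sum_ay_a\Bigr|\le3KN^2\alpha^2+4KN\eps\le5K\alpha R^{-9}.
\]
Multiply by $\eps\sigma/\alpha$ and use $\sigma K\le1/8$.
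\end{proof}

\begin{lemma}\label{l:no}
If $V$ is as in part~1 of Lemma~\ref{l:erase}, then every policy has
$C_t\ge-\frac14\eps\tau t-6$ for all~$t$.
\end{lemma}

\begin{proof}
Let $S=X\cap U$ and $h=h_\Psi+(\eps\sigma/\alpha)V(S)$. Then $|h|\le3$.
Let $S^*$ be obtained from $S$ by applying the events that occur in the step, with $-p$ last.
Whichever arm is activated, $X'\cap U\subseteq S^*$, and so $V(X'\cap U)\ge V(S^*)$.
Apply Lemma~\ref{l:one} to $Y=V(S^*)-V(S)$ and use~\eqref{e:no}.
The expected change of the second term of $h$ is at least $-\eps\sigma f(S)-\eps R^{-9}$.

If the Reserve is ready, Lemmas~\ref{l:reserve} and~\ref{l:gate} give
\[
\Delta_t\ge\eps\bigl(\Psi(X)-2N\beta+\varphi(X)-\sigma f(S)-R^{-9}\bigr)
\ge-\eps(\tau/10+3R^{-9}).
\]
If it is spent, then $\Delta_t\ge-N\beta-\eps R-\eps\sigma K-\eps R^{-9}\ge-2R^{-9}$.
The latter case has probability at most $2\eps$.
Thus $\Ex\Delta_t\ge-\eps(\tau/10+7R^{-9})\ge-\eps\tau/4$, and \eqref{e:tele} applies.
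\end{proof}

\begin{lemma}\label{l:yes}
If $\mathcal S$, $W$ and the responses are as in part~2 of Lemma~\ref{l:erase}, then some policy
has $C_t\le-\frac34\eps\tau t+6$ for all~$t$.
\end{lemma}

\begin{proof}
\emph{The policy.}
The controller remembers a set $S\in\mathcal S$, initially empty, and writes $T=T(S)$.
If the Reserve is spent, he activates a ready Cell if there is one.
If the Reserve is ready, he activates a Cell of $X\setminus T$ if there is one.
In the remaining cases he activates the Reserve.
Call the step \emph{calm} if the Reserve is ready and $X=T$.
After the step he replaces $S$ by $S'$, using the first rule that applies:
\begin{enumerate}
\item If the Reserve is now spent, then $S'=\emptyset$.
\item If the step was calm and $X'\cap U=S*a\ne S$ for an event $a$, then $S'=S^a$.
\item If $S\subseteq X'$, then $S'=S$. Otherwise $S'=\emptyset$.
\end{enumerate}
These rules maintain $S\subseteq X$, so $T\setminus X$ consists of fast Cells.

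\smallskip\noindent\emph{The potential.}
Put
\[
\Lambda(X,S)=\sum_{i\in X\setminus T}\frac1{q_i}+\frac{|T\setminus X|}\beta,\qquad
h=h_\Psi+\frac{\eps\sigma}\alpha W(S)+4\eps R\,\Lambda(X,S).
\]
Then $0\le\Lambda\le N/\beta\le R^{11}$ and $|h|\le3$.

Suppose that the Reserve is ready, and let $X^*$ be the ready set after stages 1 and~2.
If $X\setminus T\ne\emptyset$, stage~1 lowers $\Lambda(\cdot,S)$ by $1$ in expectation.
If $X\subsetneq T$, the tick of a missing fast Cell does the same.
Ticks outside $T$ raise $\Lambda(\cdot,S)$ by at most $N\beta R\le R^{-8}$ in expectation.
Further, $(X',S')=(X^*,S)$ unless an event or a mishap occurs, which has probability at most
$N\alpha+N\eps\le2R^{-19}$. Altogether
\begin{equation}\label{e:lambda}
\Ex\Lambda(X',S')-\Lambda(X,S)\le-[X\ne T]+3R^{-8},
\end{equation}
where $[X\ne T]$ is $1$ if $X\ne T$ and $0$ otherwise. We now distinguish three cases.

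\smallskip\noindent\emph{The step is calm.}
The Reserve is activated, and Lemma~\ref{l:one} applies to $Y=W(S')-W(S)$ with
$y_a=W(S^a)-W(S)$. By Lemmas~\ref{l:reserve} and~\ref{l:gate}, and by \eqref{e:lambda}
and~\eqref{e:yes},
\begin{align*}
\Delta_t&\le\eps\Bigl(\Psi(T)+2N\alpha+\varphi(T)+\sigma\sum_ay_a+R^{-9}+12R^{-7}\Bigr)\\
&\le\eps\bigl(-\tau+\tau/10+13R^{-7}\bigr)\le-\tfrac45\eps\tau.
\end{align*}

\noindent\emph{The Reserve is ready and $X\ne T$.}
Here $\Delta_\Psi\le2\eps$, and the holding cost is at most $\eps R$.
The second term of $h$ grows in expectation by at most
$(\eps\sigma/\alpha)\cdot2K\cdot2R^{-19}\le\eps R/2$. By~\eqref{e:lambda},
\[
\Delta_t\le\eps\bigl(2+R+R/2-4R+12R^{-7}\bigr)\le-\eps\le-\tfrac45\eps\tau.
\]

\noindent\emph{The Reserve is spent.}
Then $S=S'=\emptyset$, and Lemma~\ref{l:reserve} gives
$\Delta_t\le N\alpha+\eps R+4\eps R^{12}\le5R^{-18}$.

\smallskip
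The last case has probability at most $2\eps$. Therefore
$\Ex\Delta_t\le-\frac45\eps\tau(1-2\eps)+10\eps R^{-18}\le-\frac34\eps\tau$,
and \eqref{e:tele} applies.
\end{proof}

\subsection{Proof of the main theorem}\label{s:main}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Membership in \EXP\ is Lemma~\ref{l:upper}. Let $L\in\EXP$ and let $w$ be a word.
Apply Lemma~\ref{l:formula}, then Lemma~\ref{l:erase}, and then the construction of
Section~\ref{s:big}. This takes polynomial time and gives two-state arms with positive
transition probabilities. Set $r=-\eps\tau/2$.

If $w\in L$, then by Lemma~\ref{l:yes} some policy has average cost at most $-\frac34\eps\tau<r$.
If $w\notin L$, then by Lemma~\ref{l:no} every policy has average cost at least
$-\frac14\eps\tau>r$.

For the discounted version take $\gamma=1-\eps\tau/48$. The discounted cost equals
$(1-\gamma)^2\sum_{t\ge1}\gamma^{t-1}C_t$. Hence a bound $at+b$ on all $C_t$, upper or lower,
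gives the bound $a+(1-\gamma)b$ on the discounted cost. The optimum is thus at most
$-\frac58\eps\tau$ if $w\in L$, and at least $-\frac38\eps\tau$ if $w\notin L$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:index}]
We check the simple fact, presumably folklore, that a two-state arm with positive transition
probabilities is indexable. Consider the arm alone, with an extra charge $\lambda$ for each
activation. It suffices to show that in each state the excess cost of activating over not
activating is strictly increasing in $\lambda$.

Call the states $0$ and $1$. Let $c(x,u)$ be the cost and $P(x,u)$ the probability of moving to
state~$1$, for the state $x$ and the action $u\in\{0,1\}$. Put $\gamma=1$ for the average
criterion. The excess cost in state $x$ is
\[
c(x,1)-c(x,0)+\lambda+\gamma\bigl(P(x,1)-P(x,0)\bigr)\delta(\lambda),
\]
where $\delta(\lambda)$ is the optimal (relative) total cost from state $1$ minus that from
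state~$0$. The function $\delta$ is continuous and piecewise affine. On an interval where the
actions $u_0,u_1$ are optimal, its slope is $(u_1-u_0)/(1-\gamma(p_1-p_0))$, where $p_x=P(x,u_x)$.
If $u_0=u_1$, the excess cost has slope $1$. Otherwise, with $p'_x=P(x,1-u_x)$, its slopes in the
states $0$ and $1$ are
\[
\frac{1-\gamma(p_1-p'_0)}{1-\gamma(p_1-p_0)}\qquad\text{and}\qquad
\frac{1-\gamma(p'_1-p_0)}{1-\gamma(p_1-p_0)}.
\]
Both are positive.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:time}]
By the time hierarchy theorem, some $L\in\EXP$ is not decidable in time $O(2^n)$.
The reduction maps long inputs of length $n$ to instances of length at most $n^d$, for some
constant $d$. Take $c=1/(2d)$. An algorithm for \RB\ that exceeded the stated bound on only
finitely many inputs would decide $L$ in time $2^{O(\sqrt n)}$, a contradiction.
The second statement holds because \PSP\ is closed under polynomial-time reductions.
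\end{proof}

\section*{Further questions}

Our discount factor is exponentially close to $1$. For a fixed factor, polynomially many bits
of precision can be obtained in polynomial space by truncating the horizon. A reduction with a
gap like ours is then impossible unless $\PSP=\EXP$. What is the exact complexity of \RB\ with a
fixed discount factor?

The proof also depends on widely separated time scales. Does \RB\ become easier when all
transition probabilities are at least a fixed positive constant, or when all numbers are
written in unary?

Finally, Lemma~\ref{l:upper} gives time $2^{O(n)}$, while Corollary~\ref{c:time} gives only
$2^{n^c}$ for some $c>0$. It would be interesting to know whether the lower bound can be raised
to $2^{n^{1-o(1)}}$.

\end{document}
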